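# Deforming Fano 3-folds to have K3 elephants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Altınok, Brown & Reid that a Fano 3-fold with terminal singularities, together with any anticanonical divisor, deforms to a quasismooth Fano 3-fold with a quasismooth anticanonical K3 surface. This was known for divisors with isolated singularities. The theorem applies to all but 264 of the 39,550 candidate Hilbert series in the Graded Ring Database. It imposes the K3 bound on the basket and Picard number, and it makes Takagi's genus bound $g\le8$ unconditional.

**Contents.** 1. Introduction. 2. Terminal 3-folds. 3. Numerical invariants of flips. 4. Reducible elephants. 5. Contractions with non-positive discrepancy. 6. Applications to classifying Fano 3-folds. 7. Proof of the main theorem.

## 1 Introduction

A *Fano 3-fold* is a normal projective 3-fold $X$ with terminal singularities and $-K_X$ ample. An *elephant* is a member of $|-K_X|$. The classification of smooth Fano 3-folds starts from the fact that the general elephant is a K3 surface. With non-Gorenstein singularities this fails, and it can happen that no elephant is normal. We show that the failure always disappears after a small deformation.

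### 1.1 Motivation

**Graded rings.** The Graded Ring Database [ABR, BKR] lists the candidate Hilbert series of Fano 3-folds, and its approach is modelled on polarised K3 surfaces. Constructions of the candidates, such as those of Coughlan & Ducat [CD] from cluster varieties, look for quasismooth 3-folds. The conjecture of Altınok, Brown & Reid [ABR, 4.8.3] says that neither reduction loses anything when $|-K_X|\neq\emptyset$.

**Earlier results.** Shokurov [Sh] and Reid [Re] found Du Val elephants in the smooth and Gorenstein cases. Alexeev [Al] found them on a birational model when $|-K_X|$ moves enough. Namikawa [Na2] smoothed Gorenstein Fano 3-folds. The closest work is Sano's, and we use it in the following form.

**Theorem 1.1** (Sano, Takagi). *Let $X$ be a Fano 3-fold.*

1. *Deformations of $X$ are unobstructed* [Sa1].
2. *$X$ deforms to have only quotient singularities and points of type $A_{1,2}/4$, that is, $(x_1x_2+y^2+z^3=0)/\frac14(1,1,3,2)$* [Sa2].
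3. *If an elephant is normal near the non-Gorenstein points, then some elephant is normal* (Takagi; see [Sa3, §3.1]).
4. *If an elephant $D$ has isolated singularities, then $(X,D)$ deforms to a quasismooth pair* [Sa3].

### 1.2 Main results

**Theorem 1.2.** *Let $X$ be a Fano 3-fold and $D\in|-K_X|$ any elephant. There is a deformation $(X_t,D_t)$ of $(X,D)$ over a disc such that, for $t\ne0$, the 3-fold $X_t$ is quasismooth and $D_t\in|-K_{X_t}|$ is a quasismooth K3 surface. Thus the only singularities of the pair are of the form $\frac1r(a,-a)\subset\frac1r(1,a,-a)$.*

There is no assumption on the Picard number or on $\mathbb Q$-factoriality, and $D$ may be reducible or nonreduced. The statement is false for klt singularities [Sa3].

**Corollary 1.3.** *If $h^0(-K_X)>0$, then $\rho(X)+\sum(r-1)\le20$, where the sum is over the basket of $X$.*

**Corollary 1.4.** *Suppose that $X$ is not Gorenstein and that $-K_X$ generates the $\mathbb Q$-Cartier Weil divisors modulo numerical equivalence. Then the genus $g=h^0(-K_X)-2$ is at most $8$.*

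Altınok, Brown & Reid also expect $X$ to deform to a quasismooth 3-fold when $|-K_X|$ is empty. We do not treat that case.

### 1.3 Outline of the paper

Suppose that a generic pair $(X,D)$ has $D$ non-normal. We blow up its worst singularity and make a sequence of inverse flips. The game must end by contracting $D$, since otherwise it produces a reducible elephant that Riemann–Roch forbids (§4). Each inverse flip lowers the expected number of moduli (§3). As $X$ is generic, no moduli are really lost, so the total drop is bounded by an obstruction space coming from the last contraction (§5). In §7 we show that Riemann–Roch requires a larger drop than this. The corollaries are deduced in §6.

The game follows Alexeev [Al] and Corti [Co], and §4 is a numerical version of Reid's argument [Re]. The reduction to hyperquotients in §5 is as in Jiang [Ji], and the use of Riemann–Roch on a crepant divisor is as in Kawakita [Kk2]. Obstructing a ruled surface by Hodge theory goes back to Wilson [Wi].

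### 1.4 Conventions and terminology

- We work over $\mathbb C$ and write $L=-K$ on every 3-fold.
- Divisors are $\mathbb Q$-Cartier Weil divisors unless stated otherwise, and birational transforms keep their names. We write $\chi(M)=\chi(\mathcal O(M))$ and $M|_S=\mathcal O(M)/\mathcal O(M-S)$.
- *Quasismooth* means smooth on the local index one covers.
- We use standard facts from [KM98, BCHM] freely. *Vanishing* means Kawamata–Viehweg vanishing.
- We use the classification of terminal points [Mo1, YPG]. The index one cover has simply connected link and torsion free class group, so every divisor is locally a multiple of $K$. We give the generator of $\omega$ weight $1$. The coordinates $x,y,z,t$ then have weights $(1,a,-a,0)$, or $(1,1,3,2)$ in index $4$.

## 2 Terminal 3-folds

In this section $V$ is a projective terminal 3-fold with $\chi(\mathcal O_V)=1$.

### 2.1 Riemann–Roch

Put $q(M)=\chi(M)-\chi(M+K)-1$. Reid's formula [YPG, 10.2, 10.3] gives
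$$q(M)=1+\tfrac12LM^2-\sum_Q\ell_Q(M),\qquad \ell_Q(M)=\frac{j(r-j)}{2r}.\tag{2.1}$$
Here $Q$ runs over the basket, $r$ is its index, and $0\le j<r$ is the class of $M$ under a suitable identification of the local class group with $\mathbb Z/r$. Each $\ell_Q$ is subadditive and $q$ is integer valued. Therefore
$$LAB>0\quad\Longrightarrow\quad q(A+B)\ge q(A)+q(B).\tag{2.2}$$

### 2.2 The tangent complex

Let $\mathbb T_V$ be the tangent complex of the stack of index one covers of $V$. Its cohomology sheaves are $T_V$ in degree $0$ and a sheaf of finite length in degree $1$. Put
$$t^i(V)=\dim\mathbb H^i(\mathbb T_V),\qquad\theta(V)=\chi(\mathbb T_V)-\chi(L).$$
The space $\mathbb H^1(\mathbb T_V)=H^1(V_{\rm sm},T)$ classifies first order deformations. The space $\mathbb H^i(\mathbb T_V)$ is dual to $H^{3-i}(\Omega(K))$, where $\Omega(K)=(\Omega^1_V\otimes\omega_V)^{**}$.

Suppose that this stack is locally a hypersurface in a weighted blowup of $\mathbb A^n/\mu_r$, with exceptional divisor $F$ and coordinate divisors $D_i$. By the Euler sequence, $\mathbb T_V$ is the complex
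$$\mathcal O\longrightarrow\mathcal O(F)\oplus\bigoplus\mathcal O(D_i)\longrightarrow\mathcal O(V)\tag{2.3}$$
on $V$, in degrees $-1,0,1$. The last term is omitted if there is no equation. The sheaves $\mathcal O(D_i)$ and $\mathcal O(V)$ are relatively ample.

For a prime divisor $S$, let $\widetilde{\mathcal K}$ be the sheaf of sections of $K$ over the normalisation of $S$, taken on index one covers.

**Lemma 2.1.** *Suppose that $L-sS$ is ample for some $s>0$. There is an exact sequence*
$$0\to\Omega(K)\to\mathcal G\to\mathcal R\to0$$
*with $H^1(\mathcal G)=0$ and $\mathcal R$ supported on $S$. If $s$ can be taken arbitrarily small, we may assume that $\mathcal G$ has logarithmic poles along $S$ and that the residue gives $K|_S\subset\mathcal R\subset\widetilde{\mathcal K}$.*

*Proof.* Let $\nu$ be a log resolution, and let $B$ be the sum of $S$ and the exceptional divisors. Choose a small effective exceptional $\mathbb Q$-divisor $F$ with $A=\nu^*(L-sS)-F$ ample. By [AMPW, Theorem 2.1.1] and Serre duality, $H^1(\Omega^1(\log B)(-\lceil A\rceil))=0$. Let $\mathcal G$ be the direct image of this sheaf.

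Locally $\Omega(K)$ is generated by forms $\omega\otimes d\log g$, with $\omega\in\mathcal O(K)$ and $g$ a function. Since $-\lceil A\rceil\ge\lfloor\nu^*K\rfloor$, these lie in $\mathcal G$. So do the same forms with $g$ an equation for a multiple of $S$. Away from $S$ we have $\mathcal G=\Omega(K)$ by reflexivity. For small $s$ we have $-\lceil A\rceil=\lfloor\nu^*K\rfloor$, which gives the last statement. ∎

### 2.3 The first blowup

The *standard blowup* of $\frac1r(1,a,b)$, where $a+b=r$, has weights $\frac1r(1,a,b)$. An $A_{1,2}/4$ point has two standard blowups, with weights $\frac14(5,1,3,2)$ and $\frac14(1,5,3,2)$. In each case the exceptional divisor $E$ has discrepancy $1/r$, with $L|_E=\mathcal O(1)$ and $E|_E=\mathcal O(-r)$. Put
$$n_d=h^0(\mathcal O_E(d)),\qquad e_d=n_d-n_{d-1}\ge0.$$
Then $\chi(\mathcal O_E(d))=n_d$ for $d\ge-r$, and $n_1,e_r\geq1$. For $A_{1,2}/4$ we have $(n_1,\dots,n_5)=(1,2,3,4,6)$.

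**Lemma 2.2.** *Let $X$ be a Fano 3-fold with only quotient and $A_{1,2}/4$ points. Let $D$ be a prime elephant such that $(X,D)$ is not canonical at some non-Gorenstein point. Then the canonical threshold $c$ of $D$ is at most $\frac13$.*

*There is a divisorial contraction $\mu\colon(E\subset Y)\to X$, crepant for $(X,cD)$, where $Y$ has only quotient and $A_{1,2}/4$ points. The transform $S$ of $D$ satisfies $L_Y\sim S+kE$ with $k\ge1$, and one of the following holds.*

- (a) *$\mu$ is a standard blowup, $c=1/(kr+1)$, $\chi(L_Y)=\chi(L_X)$ and $\theta(Y)\ge\theta(X)$.*
- (b) *$\chi(L_Y)\le\chi(L_X)-2$ and $\theta(Y)\ge\theta(X)+1$.*

*Proof.* **Claim 1:** *A pair $(X,\Delta)$ is canonical near a singular point if the standard blowups have discrepancy $\ge0$.*

For quotient points this is due to Kawamata [Ka]. For $A_{1,2}/4$, scale $\Delta$ up until one standard blowup is crepant. On that blowup $\Delta|_E\equiv\mathcal O(1)$. The system $|\mathcal O_E(5)|$ is free and ample, and $\mathcal O(1)\cdot\mathcal O(5)=1$. So $\Delta$ has multiplicity at most $1$ at smooth points of $E$. The only singular point is $\frac15(1,3,2)$, and its standard blowup extracts the other standard divisor. Kawamata's result applies there, proving the claim.

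Discrepancies of $(X,D)$ are integers. So the threshold at a non-canonical singular point is $1/(kr+1)\le\frac13$ for some $k\ge1$. If no standard blowup is crepant for $(X,cD)$, take any crepant extremal extraction [Co, 2.10]. By Claim 1 its centre lies in the smooth locus.

**Claim 2:** *A standard blowup satisfies* (a).

Vanishing gives $R\mu_*\mathcal O(L_Y)=\mathcal O(L_X)$. Vector fields on the cover are generated in weights $>-r$; for $A_{1,2}/4$, use the Euler and Hamiltonian fields. Invariant fields therefore have weight $\ge0$, and $\mu_*T_Y=T_X$. No term of (2.3) has higher direct images. So $R^2\mu_*\mathbb T_Y=0$, and $R^1\mu_*\mathbb T_Y=0$ for a quotient point. For $A_{1,2}/4$, the latter lies in the part of the Jacobian ring $\mathbb C[z]/z^2$ of weight $\ge6$, which is zero. Hence $\chi(\mathbb T_Y)=\chi(T_X)\ge\chi(\mathbb T_X)$.

**Claim 3:** *An extraction with centre in the smooth locus satisfies* (b).

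If the centre is a point, then $\mu$ has weights $(1,a,b)$ by [Kk1]. Let $N(d)$ count the monomials of weight $<d$. Then $\chi(L)$ drops by $N(a+b)=N(a)+N(b)+a+b$. By (2.3), $\chi(\mathbb T)$ drops by $1+N(a)+N(b)$.

If the centre is a curve $Z$, then $\operatorname{mult}_ZD\ge3$. So $Z$ lies in the one-dimensional scheme cut out by the multiplier ideal of $(1-\eta)D$, for small $\eta>0$. Nadel vanishing gives $H^1(\mathcal O_Z)=0$. Thus $Z\cong\mathbb P^1$ and $\mu$ is its blowup. Here $\chi(L)$ drops by $LZ+1$ and $\chi(\mathbb T)$ by $LZ$. ∎

## 3 Numerical invariants of flips

Let $\pi^\pm\colon Y^\pm\to Z$ be a terminal flip or flop over an analytic germ. The exceptional curves $C^\pm$ may be reducible. In a flip, $L$ is ample on $Y^-$, and $0<LC<1$ for each component $C$ of $C^-$ [Mo2, 2.3]. A divisor $M$ on a flip has *slope* $n$ if $M\equiv nL$ over $Z$.

Suppose that sheaves or complexes $\mathcal F^\pm$ are identified away from $C^\pm$. Let $\Delta(\mathcal F)$ be the local contribution to $\chi(\mathcal F^-)-\chi(\mathcal F^+)$. It is the length of $R^1\pi^+_*$, minus the length of $R^1\pi^-_*$, plus the index of $\pi^+_*$ in $\pi^-_*$. It is additive in exact triangles. Put
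$$\phi(M)=\Delta(\mathcal O(M)),\qquad\psi(M)=\phi(M)-\phi(M-L),\qquad\tau=\Delta(\mathbb T)-\phi(L).$$
These are the increases in $\chi(M)$, $q(M)$ and $\theta$ on passing from $Y^+$ to $Y^-$.

**Lemma 3.1.** *Let $M$ have slope $n$ on a flip.*

1. *$\phi(M)=-\phi(K-M)$, and so $\psi(-M)=\psi(M)$.*
2. *If $-1\le n\le0$ then $\phi(M)=0$.*
3. *If $n\ge0$ then $\phi(M)\ge0$. The inequality is strict if $(M+L)C>1$ for some component $C$ of $C^-$.*

*Proof.* Let $l^\pm(M)$ be the length of $R^1\pi^\pm_*\mathcal O(M)$. By local duality, $l^\pm(M)+l^\pm(K-M)$ is the length of $H^2_{\mathfrak m}(\mathcal O_Z(M))$ for either sign. This gives (1). By vanishing, $l^-(M)=0$ for $n\ge-1$ and $l^+(M)=0$ for $n\le-1$. This gives (2), and also $\phi(M)=l^-(K-M)$ for $n\ge0$. Finally, $\mathcal O(K-M)$ maps onto a line bundle on $C\cong\mathbb P^1$ of degree at most $-(M+L)C$. ∎

### 3.1 Deforming a flip

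Call a flip or flop *simple* if $Y^-$ is quasismooth and has a quasismooth elephant $T^-$ containing no compact curve. A simple flip is *elementary* if $C^-$ is irreducible.

**Lemma 3.2.** *A flop, or a flip with $C^-$ irreducible, can be taken by successive small deformations to a finite disjoint union of simple ones. The invariants $\phi$ and $\tau$ are the sums of those of the pieces. In particular, $\psi=0$ for a flop.*

*Proof.* The deformation space of $Y^-$ is smooth and surjects onto the deformation spaces of its singular points [KM92, 11.4]. Flips and flops exist in families and commute with base change [KM92, 11.7, 11.10]. Divisor classes extend because $H^2(\mathcal O)=0$, and elephants extend because $H^1(\mathcal O(L))=0$.

Let $\Pi^\pm$ be such a family over a disc with parameter $t$, and let $\mathcal F$ be $\mathcal O(M)$ or the relative tangent complex. The modules $R^1\Pi^\pm_*\mathcal F$ are finite over the disc and commute with base change. The kernel of $t$ on either is the cokernel of $\Pi^\pm_*\mathcal F\to\pi^\pm_*\mathcal F$. This does not depend on the sign, since the direct images are reflexive. So $\Delta(\mathcal F)$ is constant in the family.

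There is a Du Val elephant $T\subset Y^-$. For a flip this is [KM92, 1.7]. For a flop, pull one back from the terminal point $Z$. First deform $Y^-$ to be quasismooth. The pair $(Y^-,T)$ is canonical, so the standard blowup shows that $T$ is quasismooth at the quotient points. Next smooth the other singular points of $T$. There is no local-to-global obstruction, since coherent sheaves on $Y^-$ have no $H^2$.

For the same reason, first order deformations of the pair now surject onto $H^1(T,T_T)\cong H^1(T,\Omega^{[1]}_T)$. Deform in a direction mapping to an ample class. The period of the 2-form of $T_t$ on each compact curve of $T$ then has positive derivative. So no effective cycle has period zero, and $T_t$ contains no compact curve.

In a simple flop $T^-C^-=0$, so $T^-$ misses $C^-$. Thus $L$ is trivial and $\psi=0$. ∎

In a simple flip, $T^-$ meets $C^-$ in one point by the connectedness theorem. So $T^-$ is a germ of type $A_{m-1}$, where $m$ is the index of this point. The pair $(Y^+,T^+)$ is canonical. Hence $T^+\to T^-$ is a crepant partial resolution, with exceptional curve $C^+$.

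**Lemma 3.3.** *A simple flip has $\tau\ge\dim\mathbb H^1(\mathbb T_{T^+})\ge1$, where $T^+$ carries the stack structure induced from $Y^+$.*

*Proof.* The triangles $\mathbb T(K)\to\mathbb T\to\mathbb T|_T$ and $\mathbb T_T\to\mathbb T|_T\to L|_T$ give
$$\tau=\Delta(\mathbb T(K))+\Delta(\mathbb T_T).$$
On $Y^-$ we have $\mathbb T(K)=\Omega^{[2]}$. Pulling forms back to a common resolution and taking the trace gives
$$H^1(Y^-,\Omega^{[2]})\to H^1(Y^+_{\rm sm},\Omega^2)=\mathbb H^1(Y^+,\mathbb T(K)).$$
This map is injective, because the source injects into $H^1(Y^-\setminus C^-,\Omega^2)$. So $\Delta(\mathbb T(K))\ge0$.

Vector fields on $T^+$ descend to $T^-$, and $\mathbb H^1(\mathbb T_{T^-})=0$. So $\Delta(\mathbb T_T)\ge\dim\mathbb H^1(\mathbb T_{T^+})$. This space contains $H^1(T_{T^+})\cong H^1(\Omega^{[1]}_{T^+})$, in which an ample class is nonzero. ∎

### 3.2 Elementary flips

Elementary flips are semistable flips of the kind studied in [HTU]. We need only what can be read from the elephant.

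**Proposition 3.4.** *An elementary flip determines positive integers $r_1,r_2$ and coprime positive integers $\alpha_1,\alpha_2$, with $m=\alpha_1r_1+\alpha_2r_2$, such that:*

1. *$\operatorname{Cl}Y^\pm=\mathbb Z^2/(r_1,-r_2)$, and the class $(p_1,p_2)$ has degree $(p_1r_2+p_2r_1)/m$ on $C^-$;*
2. *if $M$ has slope $\ge0$, then $\psi(M)=\sum\min(\alpha_1p_1,\alpha_2p_2)$, summed over the representatives of $M$ with $p_1,p_2>0$;*
3. *$\tau\ge\alpha_1+\alpha_2-1$.*

*Proof.* The class group has rank $1$. So $C^+$ is irreducible and every Weil divisor on $Y^+$ is $\mathbb Q$-Cartier. The surface $T^+$ is toric, with boundary $D_1+C^+ +D_2\sim0$. It has a point of type $A_{w_i-1}$ at $D_i\cap C^+$, where $w_1+w_2=m$, and $w_1D_1\sim w_2D_2$.

Let $r_i$ be the index of $Y^+$ at $D_i\cap C^+$. The index one cover restricts to a connected cover of $T^+$, étale off the point. So $w_i=\alpha_ir_i$, and the local class group $\mathbb Z/r_i$ embeds in $\mathbb Z/w_i$. Also $\operatorname{Pic}Y^+=\operatorname{Pic}T^+=\mathbb Z$. Hence restriction identifies $\operatorname{Cl}Y^+$ with the group of classes
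$$(p_1,p_2):=-\alpha_1p_1D_1-\alpha_2p_2D_2.$$

The map to the local class group $\mathbb Z/m$ of $Y^-$ is $\alpha_1p_1-\alpha_2p_2$. It is surjective, so the $\alpha_i$ are coprime. Its kernel $\operatorname{Pic}Y^-$ is generated by $(\alpha_2,\alpha_1)$, which therefore has degree $1$. This proves (1).

Next, $\psi(M)=\Delta(M|_T)$. Use Cox coordinates $x_1,y,x_2$ on $T^+$. The group $H^1(M|_{T^+})$ has a basis of monomials $x_1^{i_1}x_2^{i_2}y^l$ of class $M$ with $i_1,i_2<0\le l$. For the representative $(p_1,p_2)$ we have $i_j=l-\alpha_jp_j$, which gives the count in (2). Sections on $T^-$ that fail to extend to $T^+$ have $l<0\le i_1,i_2$, and these occur only in negative slope.

Finally, the cover $A_{\alpha_i-1}$ of each singular point of $T^+$ has $\alpha_i-1$ invariant deformations. These add to $h^1(T_{T^+})\geq1$ in Lemma 3.3, giving (3). ∎

**Corollary 3.5.** *Consider an elementary flip with $\tau\le3$.*

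1. *If $M$ has slope $\ge1$ and $\phi(L)=\phi(M-L)=0$, then $MC^-\le1$ and $\phi(M)\le\tau$.*
2. *If $\tau\le2$, then $\phi(L)\le\tau-1$.*
3. *If $\tau=1$, then $L$ generates the class group, $r_1$ and $r_2$ are coprime, $m=r_1+r_2$ and $LC^-=1/m$. For $0\le j<2m$ we have $\psi(jL)=\sigma(j-m)$, where $\sigma(i)$ counts the solutions of $i=i_1r_1+i_2r_2$ with $i_1,i_2\ge0$.*

*Proof.* By Proposition 3.4(3) and coprimality we may assume $\alpha_2=1$ and $\alpha_1\le\tau$.

(1) Lemma 3.1 gives $MC^-\le1$ and $\psi(L)=\psi(M-L)=0$. Attach to $(p_1,p_2)$ the interval $[-p_1/r_1,\,p_2/r_2]$. Positive representatives correspond to its interior integers. The intervals of $L$ and $M-L$ have none, so their sum has at most one. A positive representative of degree at most $1$ has $p_2\le\alpha_1$. Hence $\phi(M)=\psi(M)\le\alpha_1$.

(2) We have $\phi(L)=\psi(L)$. Since $LC^-<1$, a positive representative of $L$ has $p_2<\alpha_1\le2$.

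(3) Here $\alpha_1=1$, and $(1,1)$ is the only positive pair of degree at most $1$. Every coset of $\mathbb ZL$ contains a class $M$ with $1-LC^-<MC^-\le1$. By Lemma 3.1, $\phi(M)>0$, so $M-jL=(1,1)$ for some $j\ge0$. Thus there is only one coset. The rest follows from Proposition 3.4. ∎

### 3.3 Arbitrary flips

**Proposition 3.6.** *Every flip gives rise to a nonempty finite list of elementary flips, with invariants $\phi_j$ and $\tau_j\ge1$. Divisors with a slope pass additively to each of them, preserving $L$ and the slope, and*
$$\phi(M)=\sum\phi_j(M),\qquad\tau\ge\sum\tau_j.$$
*In particular, $\psi(M)\ge0$.*

*Proof.* Run the analytic minimal model program of $Y^-$ over $Z$, flipping one irreducible curve at a time [Mo2]. Slopes are preserved. A flip does not increase the $K$-degree of any other curve, so there are at least two steps if $C^-$ is reducible.

The program ends with a small crepant morphism $Y'\to Y^+$. This contributes nothing to $\phi$, by vanishing. It contributes nonnegatively to $\tau$, because $H^1(Y'_{\rm sm},T)$ injects into $H^1(Y^+_{\rm sm},T)$.

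Apply Lemma 3.2 to each step. The resulting union is nonempty because $\phi\ne0$, so each step has $\tau\ge1$ by Lemma 3.3. Thus a flip with reducible curve splits into flips with smaller $\tau$, and the result follows by induction on $\tau$. ∎

## 4 Reducible elephants

**Proposition 4.1.** *Let $V$ be a projective terminal 3-fold with $L$ nef and big. Suppose that $S_1+\dots+S_n\in|L|$ with $n\ge2$, where the $S_i$ are prime Weil divisors, possibly repeated, with $L^2S_i>0$. Then*
$$\sum\dim|S_i|<\dim|L|.$$

*Proof.* Pass to a small $\mathbb Q$-factorialisation. Suppose that the sum is split into nonzero parts $A+B$. The Hodge index theorem gives
$$LAB=L^2A-LA^2\ge\frac{(L^2A)(L^2B)}{L^3}>0.$$
So we can add the components one at a time and use (2.2) to get
$$\sum q(S_i)\le q(L)=\dim|L|-1.$$

It remains to show that $q(S)\ge\dim|S|$ for $S=S_i$. As $V$ is of Fano type, we can run the $S$-minimal model program, following $L+sS$ as $s$ increases from $0$. Every ray has $K\le0$. The steps at $s=0$ are flops, because $L^2S>0$. By Lemma 3.2 and Proposition 3.6, flops and flips do not increase $q(S)$. So we may assume that $S$ is nef, or is the exceptional divisor of a Mori contraction $\pi$.

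In both cases $\chi(K+S)\le0$. Indeed $h^0(K+S)=0$ as $n\ge2$, and $h^2(K+S)=h^1(-S)=0$ as $S$ is prime.

If $S$ is nef, then $\chi(S)=h^0(S)$ by vanishing. Otherwise $\mathcal O(K-S)$ has no higher direct images, and its direct image has finite colength in the canonical sheaf. Then $\chi(S)=-\chi(K-S)\ge1=h^0(S)$. ∎

## 5 Contractions with non-positive discrepancy

Throughout this section $\pi\colon V\to X'$ is a birational morphism of normal projective 3-folds. Its exceptional locus is a prime divisor $S$, with $-S$ relatively ample. We assume that
$$K_V+\epsilon S=\pi^*K_{X'},\qquad0\le\epsilon<\tfrac13,$$
that $(V,\epsilon S)$ is terminal, and that $-K_{X'}$ is ample. So $S$ is the only exceptional divisor over $X'$ with discrepancy $\le0$. Lemma 2.1 applies for all $s$ slightly greater than $\epsilon$.

If $M\equiv\lambda S$ over $X'$ with $\lambda\le0$, then $R^i\pi_*\mathcal O(M)=0$ for $i>0$. If also $\lambda>-1$, then $\pi_*\mathcal O(M)=\mathcal O_{X'}(M)$. Together with Serre duality this gives
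$$\chi(V,M)=\chi(X',M)\qquad\text{for }-1<\lambda<1-\epsilon.\tag{5.1}$$

### 5.1 Toric weights

Let $\mu_r$, $r>1$, act diagonally on a singular cDV point $(f=0)\subset\mathbb A^4$, freely off the origin. Let $N\supset\mathbb Z^4$ be the lattice of $\mathbb A^4/\mu_r$. For $\beta\in N$ with nonnegative entries, put $a(\beta)=\sum\beta_i-\beta(f)-1$, and let $f_\beta$ be the initial form. Call $\beta$ *bad* if $\beta\notin\mathbb Z^4$ and $a(\beta)\le0$.

**Lemma 5.1.**

1. *If there is a bad weight, then there is a primitive one with positive entries such that no variable divides $f_\beta$. The exceptional divisors of its normalised weighted blowup have discrepancy $\le0$, and $\le-1$ if they lie in the conductor.*
2. *If the singularity is isolated and there is no bad weight in any eigencoordinates, then the quotient is terminal.*
3. *If $f=x^2+g(y,z,t)$ with $g\in\mathfrak m^3$ and there is no bad weight, then $r\le3$. If $r=3$, none of $y,z,t$ is invariant.*

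*Proof.* (1) As cDV points are canonical, $a(\beta)+1$ is positive on the orthant minus the origin. So there are finitely many bad weights. Take one with $\sum\beta_i$ maximal. If $x_i$ divided $f_\beta$, then increasing $\beta_i$ by $1$ would give another. The coordinate subspace spanned by the axes with $\beta_i=0$ is fixed by a nontrivial group element, so it meets $(f=0)$ only at the origin. If it were nonzero it would be an axis, and its coordinate would divide $f_\beta$. Now divide $\beta$ to make it primitive. Every component of $(f_\beta=0)$ meets the open orbit of the toric exceptional divisor, and adjunction there gives the discrepancies.

(2) This is the content of Reid's proof of Mori's classification [YPG, §§6–7]. That proof uses terminality only through these inequalities, and the resulting normal forms are terminal by [KSB, 6.5].

(3) Replace $f$ by a general combination of its monomials and of all monomials of large degree with the same character. This is a Newton nondegenerate isolated cDV point with no bad weight. A toric resolution shows that its quotient is terminal. It is therefore of type $cD/2$, $cE/2$ or $cD/3$. ∎

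### 5.2 Contraction to a point

Suppose that $\pi(S)$ is a point $P'$, and put $h=h^0(K|_S)$. Vanishing for $0$, $-S$, $K$ and $K-S$, with duality, shows that $R^2\pi_*\mathcal O(S)$ has length $h$ and that
$$\chi(-S)=0,\qquad\chi(S)=1+h.\tag{5.2}$$

**Proposition 5.2.** *We have $t^2(V)\le h$.*

*Proof.* **Case $\epsilon>0$.** A crepant divisor over the index one cover of $P'$ would lie over a divisor of log discrepancy $1/e$, for an integer $e$. There is none, since $\frac23<1-\epsilon<1$. So the cover is terminal.

We claim that $\pi$ is a weighted blowup whose toric exceptional divisor $F$ restricts to $S$. This is clear if the cover is smooth. Otherwise Lemma 5.1(2) gives a bad weight, which we choose as in Lemma 5.1(1). Its blowup is normal, and its only exceptional divisor is $S$. So the blowup is $V$.

Suppose that $F|_V=eS$ with $e\ge2$. Then $V$ has equation $g^e+uf_1+u^2f_2+\cdots$, where $F=(u=0)$. This is singular along the curve $u=g=f_1=0$. But the orbifold charts are étale in codimension $1$ over $V$, so they are terminal. This proves the claim. Being Gorenstein, the charts are the index one covers.

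By (2.3), $R^2\pi_*\mathbb T_V$ is a quotient of $R^2\pi_*\mathcal O(S)$. Dually, $\dim H^1_S(\Omega(K))\le h$. By Lemma 2.1, $H^1_S(\Omega(K))\to H^1(\Omega(K))$ is surjective.

**Case $\epsilon=0$.** Now $t^2(V)\le h^0(\mathcal R)\le1$. Let $r$ be the index of $P'$. If $r=1$ then $h=1$ and we are done. So suppose that $r>1$ and that $\mathcal R$ has a nonzero section.

Let $\widetilde S\subset\widetilde V$ be the pullback under the index one cover of $P'$. Then $\widetilde V$ is Gorenstein terminal, $\widetilde S$ is Cartier, and the only cohomology of $\mathcal O_{\widetilde S}$ is the constants. In particular $h=0$. The Lefschetz formula [BFQ] for $\mathcal O_{\widetilde S}$ gives:

$(*)$ Every nontrivial $\gamma\in\mu_r$ has a fixed point on $\widetilde S$ at which $\widetilde S$ has no $\gamma$-invariant equation.

Indeed, an invariant equation makes the local term at that point zero, whereas the total is $1$.

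Our section is a locally constant function on the normalisation of $\widetilde S$, with a faithful character. So $\widetilde S=S_0+\dots+S_{r-1}$, with components permuted cyclically. We may take the values to be $\zeta^j$, for a primitive $r$th root of unity $\zeta$.

Locally these values are the residues of a logarithmic 1-form. For an isolated rational singularity with punctured neighbourhood $U$, the map $d\log\colon\operatorname{Pic}U\otimes\mathbb C\to H^1(U,\Omega^1)$ is injective. (Compare [Na1, Lemma 2.2]. It is injective into $H^1(\Omega^1(\log))$ on a resolution, which injects into $H^1(U,\Omega^1)$ by Steenbrink's vanishing theorem.) Hence, in each local class group of $\widetilde V$ tensored with $\mathbb C$,
$$\sum\zeta^jS_j=0=\sum S_j.$$

If $r=2$ or $3$, these relations make $S_0$ Cartier. If $r=4$, they make $S_0+S_1$ Cartier. In each case $\widetilde S$ is the norm of a Cartier divisor under a nontrivial subgroup, contradicting $(*)$.

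If $r\ge5$, apply $(*)$ to a generator. We get a point of index $r$ on $V$ where $S$ is not Cartier. Then $S_0$ is not Cartier above it, so it is not a quotient point. Its basket therefore contains at least two equal points with $\ell_Q(S)=j(r-j)/2r>0$. But $\sum\ell_Q(S)=1$ by (2.1) and (5.2). If $j\not\equiv\pm1$, the two points contribute more than $1$. If $j\equiv\pm1$, they leave $1/r$, whereas every nonzero $\ell_Q$ is at least $\frac14$. ∎

**Proposition 5.3.** *We have $h\le3$. If $\epsilon<\frac15$, then $h\le1$.*

*Proof.* Assume $h\ge2$, so that $\epsilon>0$. Let $\widehat S$ be the minimal resolution of the normalisation of $S$, and let $A$ be the pullback of $K_V$. Adjunction gives
$$K_{\widehat S}+\Theta\equiv-nA,\qquad\Theta\ge0,\qquad n=(1-\epsilon)/\epsilon>2.$$
We must show that $h\le3$ and $n\le4$. The sections of $K|_S$ give $A\equiv d\Gamma+\Xi$, where $\Xi\ge0$ is the fixed $\mathbb Q$-divisor and $\Gamma$ is a general irreducible moving curve. We have
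$$\Gamma^2+2\ge-K_{\widehat S}\Gamma\ge nA\Gamma\ge nd\,\Gamma^2.$$
If $\Gamma^2>0$, this forces $\Gamma^2=d=1$, so $n\le3$ and $h\le3$.

Suppose that $\Gamma^2=0$. Then $d\ge h-1$ and $0<A\Gamma=\Xi\Gamma<1$. So $\Gamma$ meets a curve $B$ lying over a non-Gorenstein point. Any such $B$ has a coefficient $\kappa\in(0,1)$ in $\Xi$. The $h$ sections are eigenfunctions of weight $-1$, and their leading terms along $B$ are independent. So there are at least $h$ monomials of weight $-1$ and of order $\kappa$ along $B$.

From the weights, $\operatorname{ord}x\ge1-\kappa$ and $\operatorname{ord}yz\ge1$. Say $\operatorname{ord}z\ge\frac12$. If $\kappa<\frac34$, then also $\operatorname{ord}t>\kappa$. In that case there is at most one monomial of each of the shapes
$$y^i,\qquad xy^j,\qquad x^2y^l,\qquad z,$$
and there are no others. If $\kappa<\frac12$, only the first shape occurs. Hence $\kappa\ge\frac12$ and $n\le4$. It also follows that $B$ is unique, $B\Gamma=1$ and $A\Gamma=\kappa$.

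Now suppose that $h\ge4$, and put $b=-B^2$. From $AB=0$ we get $\kappa b\ge3$. From $(K_{\widehat S}+\Theta)B=0$, the coefficient of $B$ in $\Theta$ is at least $1-2/b$. Intersecting with $\Gamma$ gives
$$2\kappa<n\kappa\le1+2/b\le1+2\kappa/3.$$
So $\kappa<\frac34$, and all four shapes occur. Then $\operatorname{ord}z=\kappa$ and $\operatorname{ord}y=1-\kappa$, so $\kappa=i(1-\kappa)$ with $i\ge2$. This forces $\kappa=\frac23$. Since $S$ is locally a multiple of $K_V$, we get $n\kappa=-(K_V+S)\Gamma\in\frac13\mathbb Z$. This contradicts $\frac43<n\kappa\le\frac{13}9$. ∎

### 5.3 Contraction to a curve

**Proposition 5.4.** *Suppose that $C=\pi(S)$ is a curve.*

1. *We have $\epsilon=0$ and $t^2(V)=0$.*
2. *Suppose also that $V$ has only quotient and $A_{1,2}/4$ points, that $\chi(\mathcal O_S)=1$ and that $\chi(K|_S)<0$. Then $S$ fails to extend to some first order deformation of $V$.*

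*Proof.* (1) A general transverse slice of $\pi$ is the minimal resolution of a klt surface point. If $\epsilon>0$, it has a curve of self-intersection $\le-3$, which forces $\epsilon\ge\frac13$. So $\epsilon=0$. Then $K$ is pulled back from a negative class on $C$, so $H^0(\widetilde{\mathcal K})=0$ and Lemma 2.1 gives $t^2(V)=0$.

(2) Since $S$ is irreducible, the transverse type is $A_1$ or $A_2$. By vanishing, $R\pi_*\mathcal O_S=\mathcal O_C$, so $C\cong\mathbb P^1$. Likewise $R\pi_*(K|_S)$ is a line bundle $\mathcal K$ on $C$, and $H^1(\mathcal K)\ne0$.

**Claim:** *The preimage $\widetilde C$ of $C$ in each local index one cover of $X'$ is smooth.*

Let the index be $r>1$. No crepant divisor is centred at the point. So the cover is a cDV point $(f=0)$, and it has no bad weight by Lemma 5.1(1).

Suppose first that the quadratic part of $f$ has rank $1$. Then $r\le3$ by Lemma 5.1(3). If $r=3$, a parameter of $C$ pulls back to an element of $\mathfrak m_{\widetilde C}^2$ of colength $3$, so $\widetilde C$ is smooth. If $r=2$, then $\widetilde C$ is a double cover of a smooth curve, so it is planar. It is also planar if the rank is at least $2$.

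It remains to exclude $\widetilde C=(x=y=g(z,t)=0)$ with $g$ singular. The pullback $\widetilde V$ of $V$ is the blowup of the ideal $(x,y,g)$, since that blowup is normal and extracts the same divisor. It is a Cartier divisor in the blowup of $\mathbb A^4$, and it meets the central $\mathbb P^2$ in a conic. The blowup of $\mathbb A^4$ is singular along a line of this $\mathbb P^2$. So $\widetilde V$ is singular, and $V$ has an $A_{1,2}/4$ point here. Hence $4\mid r$ and the rank is $2$.

Write $f=xy-g^2g'$. The three charts of $\widetilde V$ are
$$xu=g,\qquad yv=g,\qquad x'y'=g',$$
where $x'=x/g$ and $y'=y/g$. The origins of the first two lie over $A_{1,2}/4$ points. So $\mu_4$ acts on $x,y,z,t$ with weights $(1,1,3,2)$, and $g$ and $g'$ have weight $2$. The origin of the third chart then lies on $\widetilde V$ and has weights $(3,3,3,2)$. No coordinate has weight $1$, so its quotient is not terminal. This proves the claim.

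By the claim, the trace splits the inclusion $\mathcal K\subset\pi_*\widetilde{\mathcal K}$, and hence also $\mathcal K\subset\pi_*\mathcal R$. So $H^1(K|_S)\to H^1(\mathcal R)$ is injective. By Lemma 2.1, $H^1(\mathcal R)\to H^2(\Omega(K))$ is injective too. The composite is Serre dual to the obstruction map $\mathbb H^1(\mathbb T_V)\to H^1(S|_S)$, which is therefore nonzero. ∎

## 6 Applications to classifying Fano 3-folds

Let $(X_t,D_t)$ be as in Theorem 1.2. The Hilbert series and the basket are constant in this family. So is the group of divisor classes. Indeed, it is $H^2(\,\cdot\,,\mathbb Z)$ of the stack of index one covers, and the Milnor fibres of the covers are 2-connected.

*Proof of Corollary 1.3.* By the Lefschetz theorem, $\operatorname{Pic}X_t\otimes\mathbb Q$ embeds in $\operatorname{Pic}D_t\otimes\mathbb Q$. The minimal resolution of $D_t$ has a further $\sum(r-1)$ independent exceptional curves, and its Picard number is at most $20$. ∎

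*Proof of Corollary 1.4.* We may assume that $|-K_X|\ne\emptyset$. Then $X_t$ satisfies the same hypotheses as $X$, has only cyclic quotient points, and has a Du Val K3 elephant. For such 3-folds Takagi [Ta] proves $h^0(-K)\le10$. ∎

**Example 6.1.** The basket $\{\frac1{21}(1,8,13)\}$ with $h^0(-K)=1$ gives $-K^3=\frac{20}{21}$ and satisfies Kawamata's inequality $-K^3\le-3Kc_2$. By Corollary 1.3, no Fano 3-fold has these invariants.

Corollary 1.4 applies to more than 5,000 candidates in [BKR, Table 1], namely those with $g\ge9$ and nonempty basket. None of them is realised with $\operatorname{Cl}X=\mathbb Z\cdot K_X$.

## 7 Proof of the main theorem

### 7.1 The generic pair

By Theorem 1.1(1), $X$ lies in an algebraic family over a smooth irreducible base which is versal at every point. Since $H^i(\mathcal O(L))=0$ for $i>0$, the elephants form a projective bundle $\mathcal M$ over this base. Quasismooth pairs form a Zariski open subset of $\mathcal M$. It is enough to show that this subset is nonempty, since a general disc through the given point then works. By Theorem 1.1(4) and versality, it is enough to find one normal elephant.

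Let $\mathbb F$ be an algebraic closure of $\mathbb C(\mathcal M)$. From now on $(X,D)$ denotes the generic pair over $\mathbb F$. As $\mathbb F\cong\mathbb C$ abstractly, all the results above apply to it. By Theorem 1.1(2), $X$ has only quotient and $A_{1,2}/4$ points, so it is $\mathbb Q$-factorial. We assume that $D$ is not normal and derive a contradiction.

Write $D=\sum S_i$. Since $D$ is general, Bertini's theorem gives $\sum\dim|S_i|\ge\dim|L|$. So $D$ is prime by Proposition 4.1. By Theorem 1.1(3), $D$ is not normal at some non-Gorenstein point, and $(X,D)$ is not canonical there.

Take $\mu\colon Y\to X$ from Lemma 2.2. Since $D$ is general and $c<1$, the divisor $E$ also computes the canonical threshold of $|L_X|$. So
$$\dim|S|=\dim|L_Y|=\dim|L_X|.\tag{7.1}$$

### 7.2 The inverse flips

Put $H_s=L-sS$. On $Y$ we have $H_c=(1-c)\mu^*L$. For $s$ slightly less than $c$, the class $H_s$ is ample and $(Y,sS)$ is terminal. In particular $Y$ is of Fano type.

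Decrease $s$ towards $0$. The class $H_s$ stays big. When it stops being ample, it defines a birational contraction for which $-S$ is relatively ample. If $s>0$ and the contraction is small, pass to the small model on which $S$ is relatively ample. This step is crepant for $K+sS$, so the pair stays terminal. It is the inverse of a union of terminal flips, on which $S$ has slope $1/s$.

By finite generation [BCHM], the process ends at a 3-fold $V$ and a value $s=\epsilon\in[0,c)$. Either $H_\epsilon$ contracts $S$, or $\epsilon=0$ and $L^2S>0$.

In the second case $L$ is nef and big. Also $L^2E>0$, because $L=H_s+sS$ with $H_s$ ample for small $s>0$. Then Proposition 4.1, applied to $S+kE$, contradicts (7.1).

So we have a contraction $\pi\colon V\to X'$ as in §5, and $h^0(L)=1$ by (7.1). On $X'$ we have $-K\sim kE$, and $h^0(jE)=1$ for $0\le j\le k$. Over $X'$,
$$L\equiv\epsilon S,\qquad E\equiv-\frac{1-\epsilon}{k}\,S.$$
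By (5.1), $\chi(L_V)=1=\chi(L_X)$.

Apply Proposition 3.6 to all the flips. We get elementary flips with invariants $\phi_j,\tau_j$. For $M$ in the span of $L$ and $E$, put
$$\Phi(M)=\chi(V,M)-\chi(Y,M)=\sum\phi_j(M).$$

### 7.3 Counting moduli

A derivation of $\mathbb F/\mathbb C$ has Kodaira–Spencer classes in $\mathbb H^1(\mathbb T_X)$ and $\mathbb H^1(\mathbb T_V)$. These are the obstructions to lifting it to $\mathcal O_X$ and $\mathcal O_V$. By versality, the map for $X$ is surjective.

Every prime divisor of $X$ is a prime divisor of $V$. So a derivation of $\mathcal O_V$ is also a derivation of $\mathcal O_X$. Hence the Kodaira–Spencer map of $V$ has rank at least $t^1(X)$, and $t^0(V)\le t^0(X)$.

Also $t^3(X)=0$, since $\Omega(K)\subset\Omega^{[1]}$ and $X$ is rationally connected. Therefore $\chi(\mathbb T_V)-\chi(\mathbb T_X)\le t^2(V)$, and so
$$\theta(Y)-\theta(X)+\sum\tau_j\ \le\ t^2(V).\tag{7.2}$$
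By §5, $t^2(V)\le3$.

In case (b) of Lemma 2.2, this gives $\sum\tau_j\le2$. Then $\Phi(L)\le1$ by Corollary 3.5(2), whereas case (b) says that $\Phi(L)\ge2$. So $\mu$ is a standard blowup and $c=1/(kr+1)$. On every flip, $-E$ has slope $(1/s-1)/k>r$.

### 7.4 Excluding the contraction

**The image of $S$ is a curve.** Here $t^2(V)=0$, so (7.2) shows that there are no flips and $V=Y$. On $Y$ we have $\chi(L-E)=1-n_1$. If $k\ge2$, then (5.1) gives $\chi(L-E)=1$. So $k=1$. Hence
$$\chi(\mathcal O_S)=1+\chi(-E)=1,\qquad\chi(K|_S)=\chi(S)-1=-n_1<0.$$
From $\chi(\mathbb T_Y)\ge\chi(\mathbb T_X)$ and §7.3 we get $t^1(Y)\le t^1(X)$. So every first order deformation of $Y$ is a Kodaira–Spencer class. But $S$ is defined over $\mathbb F$, so it extends along each such class. This contradicts Proposition 5.4(2).

**The image of $S$ is a point.** We compute Euler characteristics on $Y$ by restricting to $E$, and on $V$ by (5.1) and (5.2). Recall that $\epsilon<1/(2k+1)$.

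| $M$ | Range | $\chi(Y,M)$ | $\chi(V,M)$ |
|---|---|---|---|
| $L$ | $k\ge1$ | $1$ | $1$ |
| $-E$ | $k\ge1$ | $0$ | $0$ |
| $L-E$ | $k\ge1$ | $1-n_1$ | $1+h$ if $k=1$, otherwise $1$ |
| $-2E$ | $k\ge2$ | $-n_r$ | $0$ |
| $L-2E$ | $k\ge2$ | $1-n_1-n_{r+1}$ | $1+h$ if $k=2$, otherwise $1$ |
| $-L-2E$ | $k\ge3$ | $-1-n_{r-1}$ | $-1$ |

The first two rows give $\phi_j(L)=\phi_j(-E)=0$ for all $j$. Corollary 3.5(1), inequality (7.2) and Proposition 5.2 now give
$$\Phi(L-E)\le\sum\tau_j\le h.\tag{7.3}$$
If $k=1$, this reads $n_1+h\le h$, which is false.

So $k\ge2$. Then $\epsilon<\frac15$, and $h\le1$ by Proposition 5.3. By (7.3), $n_1=h=1$ and there is a single elementary flip, with $\tau=1$.

Since $n_1=1$, the centre of $\mu$ is either $A_{1,2}/4$ or $\frac1r(1,a,b)$ with $2\le a<b$. In the latter case $n_r=\lfloor r/a\rfloor+3$. In both cases $n_r\le r$.

On the elementary flip, $\phi(L-E)=1$ and $(L-E)C^-\le1$. By Corollary 3.5(3), $L-E=mL$. Thus $-E=(m-1)L$, and $m-1>r$. The rows for $-2E$ and $L-2E$ give
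$$n_r=\sum_{i=0}^{m-2}\sigma(i),\qquad\sigma(m-1)=\begin{cases}2+e_{r+1}&\text{if }k=2,\\1+e_{r+1}&\text{if }k\ge3.\end{cases}$$

Say $r_1\le r_2$. If $r_1=1$, then $n_r\ge m-1>r$, which is impossible. So $r_1\ge2$. Then $\sigma(m-1)\le1$, with equality only if $r_1$ divides $m-1$. Hence $k\ge3$, $e_{r+1}=0$ and $r_1\mid m-1$.

The last row of the table now gives $\sigma(m-2)=e_r\ge1$, which forces $r_1=2$. Therefore
$$n_r=\frac{m-1}2+1>\frac r2+1.$$
The condition $e_{r+1}=0$ excludes $A_{1,2}/4$, and it excludes $a=2$. For $a\ge3$, the inequality $\lfloor r/a\rfloor+2>r/2$ holds only for $(a,b)=(3,4)$. But then $e_{r+1}=e_8=1$.

This last contradiction shows that the generic elephant is normal, and Theorem 1.2 follows. ∎
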